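\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4}
\usepackage[english]{babel}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Confdim}{Confdim}

\title{Hyperbolic groups act geometrically on Busemann spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

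\begin{document}

\maketitle

\begin{abstract}
We prove that every Gromov hyperbolic group acts properly and cocompactly by isometries on a proper, uniformly convex Busemann space. The space is a subset of an affine $\ell^p$-space with its induced length metric, where $p\geq 2$ is any number larger than the conformal dimension of the boundary. It is infinite dimensional in general. As an application, hyperbolic groups whose boundary has conformal dimension less than two are CAT(0). Together with a recently announced hyperbolic group that is not CAT(0), our result also shows that a group may act geometrically on a Busemann space without doing so on any CAT(0) space.
\end{abstract}


\section{Introduction}

Let $X=(X,d)$ be a metric space. By a \textit{geodesic} we mean a path $c\colon[0,1]\to X$ with $d(c(s),c(t))=\abs{s-t}\,d(c(0),c(1))$ for all $s,t\in[0,1]$. A \textit{bicombing} assigns to each pair $(x,y)$ of points a geodesic $\sigma_{xy}$ from $x$ to $y$. It is \textit{consistent} if subsegments of the chosen geodesics are again chosen, and \textit{convex} if
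\begin{equation}\label{Eq:convex}
t\mapsto d(c(t),c'(t)) \quad\text{is convex on }[0,1]
\end{equation}
for any two chosen geodesics $c$, $c'$. A geodesic space in which \eqref{Eq:convex} holds for \emph{all} pairs of geodesics is a \textit{Busemann space}. Such a space is uniquely geodesic, and every CAT(0) space is an example. Normed spaces show how these notions differ. The linear segments always form a consistent convex bicombing, the Busemann property means that the norm is strictly convex, and the CAT(0) property means that it is Euclidean.

A group acts \textit{geometrically} on a proper metric space if it acts properly and cocompactly by isometries. A long-standing problem, which goes back to Gromov \cite{gromov}, is to determine how much non-positive curvature can be realized by a geometric action of an arbitrary hyperbolic group. Building on Lang's work on injective hulls \cite{lang}, Descombes and Lang \cite[Theorem~1.3]{DL} obtained a geometric action on a space with a consistent convex bicombing, and this is one of the motivations for the study of bicombings by Basso and Miesch \cite{BM}. The space in question is made of polytopes with the maximum norm, so its geodesics are in general far from unique. At the other end of the scale, a recent preprint of OpenAI \cite{openai} constructs a hyperbolic group that acts geometrically on no proper CAT(0) space.

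In the hierarchy of \cite{DL}, the one condition between these two is the Busemann property. Haettel, Hoda and Petyt \cite{HHP} asked whether it can always be achieved by a cell complex with $\ell^p$-metrics on its cells, with $p$ depending on the group; see also \cite[Question~7.1]{GAGTA}. Our main result is that every hyperbolic group does have a Busemann model.

\begin{theorem}\label{Thm:main}
Every hyperbolic group $\Gamma$ acts geometrically on a proper Busemann space $X$. Moreover, $X$ can be chosen such that for some $p\in[2,\infty)$,
\begin{equation}\label{Eq:clarkson}
d(z,m)^p\leq \tfrac12\, d(z,x)^p+\tfrac12\, d(z,y)^p-2^{-p}\,d(x,y)^p
\end{equation}
whenever $x,y,z\in X$ and $m$ is a midpoint of $x$ and $y$. If $\Gamma$ is non-elementary, then one may take any $p\geq 2$ with $p>\Confdim(\partial\Gamma)$.
\end{theorem}

Here $\Confdim(\partial\Gamma)$ denotes the Ahlfors regular conformal dimension of the Gromov boundary. It is always finite, and its definition is recalled in the appendix. Inequality \eqref{Eq:clarkson} is the metric form of Clarkson's inequality in $\ell^p$, and it implies that $X$ is uniformly convex. For $p=2$ it characterizes CAT(0) spaces, so we obtain a criterion that depends only on the quasi-isometry class of the group.

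\begin{corollary}\label{Cor:cat0}
A non-elementary hyperbolic group $\Gamma$ with $\Confdim(\partial\Gamma)<2$ acts geometrically on a proper CAT(0) space.
\end{corollary}

Applied to the group of \cite{openai}, Theorem~\ref{Thm:main} separates the two classical notions of non-positive curvature on the level of groups. This is the only place where we use that preprint.

\begin{corollary}\label{Cor:separation}
There is a group that acts geometrically on a proper Busemann space but on no proper CAT(0) space.
\end{corollary}

We now describe the spaces that appear in Theorem~\ref{Thm:main}. Throughout the article, $2\leq p<\infty$ and $\norm{\cdot}$ is the $\ell^p$-norm. Given a countable set $I$ and a point $o\in\R^I$, we call $E=o+\ell^p(I)\subset \R^I$ an \textit{affine $\ell^p$-space}. A \textit{box} is a product $\prod_{i\in I}J_i$ of closed intervals, which may be degenerate or unbounded. If a box meets $E$ and its side lengths are $p$-summable, then it is a compact subset of $E$, and we call it a \textit{compact box}. We write $\med(x,y,z)$ for the coordinatewise median of $x,y,z\in\R^I$. A subset of $\R^I$ is \textit{median} if it is closed under this operation.

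\begin{definition}
A \textit{median box complex} in $E$ is a non-empty connected median subset $M\subset E$ that is the union of a family of compact boxes, only finitely many of which meet any given bounded set. We equip $M$ with the length metric induced by $\norm{\cdot}$.
\end{definition}

Theorem~\ref{Thm:main} is the combination of two independent statements. The first is proved in Sections~\ref{Sec:orthant} and \ref{Sec:complex}.

\begin{theorem}\label{Thm:complex}
Every median box complex in an affine $\ell^p$-space is a proper Busemann space that satisfies \eqref{Eq:clarkson}.
\end{theorem}

In finite dimensions, a median box complex is a CAT(0) cube complex with rescaled edges. The Busemann convexity of CAT(0) cube complexes with the $\ell^p$-metric is due to Haettel, Hoda and Petyt \cite[Theorem~D]{HHP}, and Theorem~\ref{Thm:complex} should be seen as an extension of their result. We give a self-contained proof, since we need arbitrary side lengths and an inequality that does not depend on the dimension. The main new ingredient is the second statement, which is proved in Section~\ref{Sec:action}.

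\begin{theorem}\label{Thm:action}
Let $\Gamma$ be a non-elementary hyperbolic group, and let $p\geq 2$ satisfy $p>\Confdim(\partial\Gamma)$. Then there are a countable $\Gamma$-set $I$, an affine $\ell^p$-space $E\subset\R^I$ and a median box complex $M\subset E$ such that $E$ and $M$ are invariant under the permutation action on $\R^I$, and the action of $\Gamma$ on $M$ is geometric.
\end{theorem}

Proper affine isometric actions of hyperbolic groups on $\ell^p$ were first constructed by Yu \cite{yu} for large $p$. Bourdon \cite{bourdon} obtained them for all $p>\Confdim(\partial\Gamma)$, using ideas of Bourdon and Pajot \cite{BP}, and our coordinates come from the same source. The point of Theorem~\ref{Thm:action} is to find a \emph{cocompact} invariant subset that is non-positively curved in its own length metric. For this we imitate Sageev's construction \cite{sageev} of a cube complex from a system of walls. Suitable walls need not exist, for instance if $\Gamma$ has property~(T). We replace them by functions $\Gamma\to[0,1]$ that pass gradually from $0$ to $1$ across a thick separating region, similar to the annuli of Bowditch \cite{bowditch}. A point of $\Gamma$ typically lies in infinitely many of these regions, which produces infinite-dimensional cells. The distant regions contribute only very short sides, and so the cells are compact.

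Infinite dimension cannot be avoided in our construction; see Example~\ref{Ex:kazhdan}. Thus we answer the question of \cite{HHP} only if compact infinite-dimensional cells are allowed, and the following remains open.

\begin{question}
Does every hyperbolic group act geometrically on a Busemann space of finite topological dimension?
\end{question}


\section{Geodesics in orthant spaces}\label{Sec:orthant}

This section treats the local models of finite-dimensional median box complexes. Let $G$ be a finite simple graph with vertex set $V$. Its \textit{orthant space} is
\[
O(G):=\big\{x\in[0,\infty)^V : x_ax_b=0 \text{ whenever $a$ and $b$ are adjacent}\big\},
\]
with the length metric $d$ induced by $\norm{\cdot}$. Note that $d(0,x)=\norm{x}$ and that $d(\lambda x,\lambda y)=\lambda\, d(x,y)$ for $\lambda\geq0$. We will show the following.

\begin{proposition}\label{Prop:orthant}
The space $O(G)$ is a Busemann space, and \eqref{Eq:clarkson} holds in $O(G)$ whenever $m=0$.
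\end{proposition}

We begin with some elementary facts that are also used in the next section. First, a geodesic space is a Busemann space if and only if
\begin{equation}\label{Eq:midpoint}
d(m,m')\leq\tfrac12\, d(x,y)
\end{equation}
whenever $m$ is a midpoint of $z$ and $x$, and $m'$ is a midpoint of $z$ and $y$. Indeed, two applications of \eqref{Eq:midpoint}, with a midpoint of $c(s)$ and $c'(t)$ as the intermediate point, show that the continuous function in \eqref{Eq:convex} is midpoint convex. We call a space \textit{locally Busemann} at a point if some open ball about this point is a Busemann space. Balls in Busemann spaces are convex, and hence are Busemann spaces themselves.

Second, let $Y$ be a median box complex, or a connected finite union of boxes in $\R^n$. Given $x\in Y$, all boxes of the family that come sufficiently close to $x$ contain $x$. Hence $d(x,y)=\norm{x-y}$ for all $y\in Y$ near $x$. It follows that the length metric $d$ is finite and induces the norm topology. Since $d$ dominates the norm distance, $Y$ is proper, and so it is geodesic by the Hopf--Rinow theorem. If two such sets coincide in a neighborhood of a point, then their length metrics coincide on a small ball about that point.

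Third, suppose that $Y$ is finite dimensional. The \textit{energy} of a Lipschitz path $c\colon[0,1]\to Y$ is $\int_0^1\norm{\dot c(t)}^p\,dt$. By Jensen's inequality, the least energy of a path from $x$ to $y$ is $d(x,y)^p$, and it is attained exactly by the geodesics.

The next two lemmas are $\ell^p$-versions of the description of geodesics in Euclidean orthant spaces by Owen and Provan \cite{OP}. Given $x,y\in O(G)$, we set
\[
A:=\{a\in V: x_a>0=y_a\},\qquad B:=\{b\in V: y_b>0=x_b\},
\]
and we let $P\subset A\times B$ be the set of adjacent pairs. On the convex set
\[
\Sigma:=\big\{s\in(0,1]^A\times[0,1)^B : s_a\leq s_b \text{ for all }(a,b)\in P\big\}
\]
we consider the strictly convex function
\[
\Phi(s):=\sum_{a\in A}\frac{x_a^p}{s_a^{p-1}}+\sum_{b\in B}\frac{y_b^p}{(1-s_b)^{p-1}}+\sum_{v\notin A\cup B}\abs{x_v-y_v}^p .
\]
For $s\in\Sigma$, let $c^s$ be the path from $x$ to $y$ with coordinates
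\[
c^s_a(t)=x_a\,\frac{\max\{s_a-t,0\}}{s_a},\qquad
c^s_b(t)=y_b\,\frac{\max\{t-s_b,0\}}{1-s_b}
\]
for $a\in A$ and $b\in B$, and with all other coordinates affine in $t$.

\begin{lemma}\label{Lem:unique}
There is exactly one geodesic from $x$ to $y$ in $O(G)$. It is the path $c^s$, where $s$ is the unique minimizer of $\Phi$ on $\Sigma$.
\end{lemma}

\begin{proof}
Neither $\spt x$ nor $\spt y$ contains two adjacent vertices. Thus every edge between vertices of $\spt x\cup\spt y$ corresponds to a pair in $P$. It follows that for every $s\in\Sigma$ the path $c^s$ lies in $O(G)$. Its energy is $\Phi(s)$.

Let $c$ be a geodesic from $x$ to $y$. For $a\in A$ let $s_a$ be the first zero of $c_a$, and for $b\in B$ let $s_b$ be the last zero of $c_b$. Then $c_a>0$ on $[0,s_a)$ and $c_b>0$ on $(s_b,1]$, so $s\in\Sigma$. Applying Jensen's inequality to each coordinate, we see that the energy of $c$ is at least $\Phi(s)$, with equality only if $c=c^s$. Since $c$ minimizes the energy, $c=c^s$ and $s$ minimizes $\Phi$. By strict convexity there is at most one minimizer.
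\end{proof}

The optimality conditions for $\Phi$ allow us to straighten a geodesic through the origin by a linear map.

\begin{lemma}\label{Lem:apex}
If $0$ is the midpoint of $x,y\in O(G)$, then for all $z\in O(G)$,
\[
d(z,x)^p+d(z,y)^p\geq 2\norm{z}^p+2\norm{x}^p .
\]
\end{lemma}

\begin{proof}
The geodesic from $x$ to $y$ consists of the linear segments from $x$ to $0$ and from $0$ to $y$. By Lemma~\ref{Lem:unique}, we have $A=\spt x$ and $B=\spt y$, and $\Phi$ is minimal at $s=(\frac12,\dots,\frac12)$. Near this point, $\Sigma$ is defined by the linear inequalities $s_a\leq s_b$, $(a,b)\in P$. The partial derivatives of $\Phi$ at $s$ are $-(p-1)2^px_a^p$ and $(p-1)2^py_b^p$. By Farkas' lemma, there are therefore multipliers $\mu_{ab}\geq0$, $(a,b)\in P$, such that
\begin{equation}\label{Eq:flow}
x_a^p=\sum_{b\,:\,(a,b)\in P}\mu_{ab}\quad(a\in A),\qquad
y_b^p=\sum_{a\,:\,(a,b)\in P}\mu_{ab}\quad(b\in B).
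\end{equation}
Let $W:=V\setminus(A\cup B)$, and define a linear map $T\colon\R^V\to\ell^p(P\sqcup W)$ by
\[
(Tw)_{(a,b)}:=\mu_{ab}^{1/p}\Big(\frac{w_a}{x_a}-\frac{w_b}{y_b}\Big),\qquad (Tw)_v:=w_v\quad(v\in W).
\]
Then $Ty=-Tx$. By \eqref{Eq:flow}, we have $\norm{Tw}=\norm{w}$ whenever $w_aw_b=0$ for all $(a,b)\in P$. This applies to all $w\in O(G)$. It also applies to $w=\dot c(t)$ if $c$ is a path in $O(G)$ that is differentiable at $t\in(0,1)$, because a non-negative function has derivative zero at an interior zero. Hence $T$ preserves the lengths of Lipschitz paths in $O(G)$, and so it is $1$-Lipschitz with respect to $d$. By Clarkson's inequality for $p\geq2$,
\begin{align*}
d(z,x)^p+d(z,y)^p&\geq\norm{Tz-Tx}^p+\norm{Tz+Tx}^p\\
&\geq 2\norm{Tz}^p+2\norm{Tx}^p=2\norm{z}^p+2\norm{x}^p. \qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:orthant}]
The second assertion is Lemma~\ref{Lem:apex}, since there $\norm{x}=\frac12d(x,y)$. We prove the first by induction on $\abs{V}$, the case $V=\varnothing$ being trivial.

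Let $w\in O(G)$ be non-zero. Let $G'$ be the subgraph induced on the vertices that are neither in $\spt w$ nor adjacent to it. Near $w$, the set $O(G)$ coincides with $\R^{\spt w}\times O(G')$. The energy of a path in this product is the sum of the energies of its two components. So the length metric of the product is the $\ell^p$-sum of the metrics of the factors, and its geodesics are the pairs of geodesics. As the $\ell^p$-norm of a pair of non-negative convex functions is convex, the induction hypothesis shows that the product is a Busemann space. Thus $O(G)$ is locally Busemann at every point other than $0$.

Let $\sigma_{xy}$ denote the unique geodesic from $x$ to $y$. Since $O(G)$ is proper, it depends continuously on $x$ and $y$ in the uniform topology \cite[I.3.13]{BH}. Fix $z\in O(G)$ and set $h(x):=\sigma_{zx}(\frac12)$. By \eqref{Eq:midpoint}, we have to show that $h$ is $\frac12$-Lipschitz. Let
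\[
S:=\big\{x\in O(G): d(z,x)=\norm{z}+\norm{x}\big\}
\]
be the closed set of all $x$ for which $\sigma_{zx}$ meets $0$.

Suppose first that $x\notin S$. Then $\sigma_{zx}$ is covered by finitely many open balls that are Busemann spaces. For $x',x''$ close to $x$, the function $t\mapsto d(\sigma_{zx'}(t),\sigma_{zx''}(t))$ is therefore locally convex, hence convex, and it vanishes at $0$. So $h$ is $\frac12$-Lipschitz in a neighborhood of $x$.

Next, let $x,y\in S$ with $\norm{x}\geq\norm{y}$. If $\norm{y}\leq\norm{z}$, then $h(y)$ lies on the segment from $z$ to $0$, which is part of $\sigma_{zx}$. Hence
\[
d(h(x),h(y))=\tfrac12(\norm{x}-\norm{y})\leq\tfrac12\,d(x,y).
\]
If $\norm{y}>\norm{z}$, then $h(y)=\lambda y$ with $\lambda:=(\norm{y}-\norm{z})/(2\norm{y})\in(0,\frac12]$, and $h(x)$ is the positive multiple of $x$ of norm $\frac12(\norm{x}-\norm{z})$. Since
\[
\tfrac12(\norm{x}-\norm{z})-\lambda\norm{x}=(\tfrac12-\lambda)(\norm{x}-\norm{y})\geq0,
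\]
we get
\begin{align*}
d(h(x),h(y))&\leq d(h(x),\lambda x)+d(\lambda x,\lambda y)\\
&=(\tfrac12-\lambda)(\norm{x}-\norm{y})+\lambda\,d(x,y)\leq\tfrac12\,d(x,y).
\end{align*}
So $h|_S$ is $\frac12$-Lipschitz.

Finally, let $x,y$ be arbitrary. If $\sigma_{xy}$ misses $S$, then the local estimate gives $d(h(x),h(y))\leq\frac12d(x,y)$. Otherwise, let $x'$ and $y'$ be the first and the last point of $\sigma_{xy}$ in $S$. The Lipschitz bound holds for the pair $(x',y')$ by the previous paragraph. It holds for $(x,x')$ and $(y',y)$ by the local estimate and the continuity of $h$. Adding the three bounds completes the proof.
\end{proof}


\section{Convexity of median box complexes}\label{Sec:complex}

Here we prove Theorem~\ref{Thm:complex}, first in finite dimensions and then by approximation. We use the Cartan--Hadamard theorem of Alexander and Bishop \cite{AB} in the following form; see \cite[Theorem~II.4.1]{BH}.

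\begin{theorem}\label{Thm:CH}
A complete, simply connected length space that is locally Busemann at every point is a Busemann space.
\end{theorem}

Its hypotheses are provided by the next lemma. The argument for simple connectivity is a classical one for spaces with a majority operation; compare \cite{taylor}.

\begin{lemma}\label{Lem:local}
Let $M\subset\R^n$ be a median box complex. Then $M$ is simply connected, and for every $x\in M$ there is an isometry from a ball about $x$ onto a ball about $0$ in an orthant space that sends $x$ to $0$.
\end{lemma}

\begin{proof}
The continuous map $\med\colon M^3\to M$ induces a homomorphism $\mu\colon\pi_1(M,x)^3\to\pi_1(M,x)$. For a loop $c$ at $x$ we have $\med(c,x,x)=\med(x,c,x)=x$ and $\med(c,c,x)=c$. Hence every $g\in\pi_1(M,x)$ satisfies
\[
g=\mu(g,g,1)=\mu(g,1,1)\,\mu(1,g,1)=1 .
\]

For the second assertion we may assume that $x=0$. Near $0$, the set $M$ coincides with a cone $C$ that is a finite union of products of the sets $\{0\}$, $[0,\infty)$, $(-\infty,0]$ and $\R$. The cone $C$ is median, because $\med$ commutes with dilations. Let $V$ consist of those standard basis vectors, and negatives of standard basis vectors, that lie in $C$. Let $G$ be the graph on $V$ in which distinct $a,b$ are adjacent if $a=-b$ or $a+b\notin C$. We claim that
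\[
\Psi\colon O(G)\to\R^n,\qquad \Psi(w):=\sum_{a\in V}w_a\,a,
\]
has image $C$.

A point of $C$ lies in one of the above products. So do the signed basis vectors that occur in it with a positive coefficient, and so does the sum of any two of them. Hence $C\subset\Psi(O(G))$. Conversely, we show that $\Psi(w)\in C$ by induction on the size of $\spt w$. If the size is at most two, this follows from the definition of $G$ and the form of $C$. Otherwise, choose three elements of $\spt w$. Then $\Psi(w)$ is the median of the three points obtained by setting one of the corresponding coordinates to zero, and these points lie in $C$. This proves the claim.

The inverse of $\Psi\colon O(G)\to C$ is given by taking positive and negative parts of coordinates, so $\Psi$ is bi-Lipschitz for the norm. If $c$ is a Lipschitz path in $O(G)$ and $\pm a\in V$, then $\dot c_a\dot c_{-a}=0$ almost everywhere. Thus $\Psi$ preserves lengths, and it is an isometry for the length metrics.
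\end{proof}

\begin{lemma}\label{Lem:finite}
Theorem~\ref{Thm:complex} holds for median box complexes $M\subset\R^n$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:local}, Proposition~\ref{Prop:orthant} and Theorem~\ref{Thm:CH}, $M$ is a Busemann space. Let $x,y,z\in M$, and let $m$ be the midpoint of $x$ and $y$. For $\varepsilon>0$, let $x_\varepsilon$, $y_\varepsilon$, $z_\varepsilon$ be the points with parameter $\varepsilon$ on the geodesics from $m$ to $x$, $y$, $z$. Then $m$ is the midpoint of $x_\varepsilon$ and $y_\varepsilon$. If $\varepsilon$ is small, Lemma~\ref{Lem:local} and Proposition~\ref{Prop:orthant} show that \eqref{Eq:clarkson} holds for $x_\varepsilon,y_\varepsilon,z_\varepsilon$. We have $d(z_\varepsilon,m)=\varepsilon\, d(z,m)$ and $d(x_\varepsilon,y_\varepsilon)=\varepsilon\, d(x,y)$. By convexity, $d(z_\varepsilon,x_\varepsilon)\leq\varepsilon\, d(z,x)$ and $d(z_\varepsilon,y_\varepsilon)\leq\varepsilon\, d(z,y)$. Dividing by $\varepsilon^p$, we obtain \eqref{Eq:clarkson} for $x,y,z$.
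\end{proof}

The Busemann property alone is not preserved under limits. It is inequality \eqref{Eq:clarkson} that makes the following approximation work.

\begin{proof}[Proof of Theorem~\ref{Thm:complex}]
We already know that $M$ is proper and geodesic. It remains to check \eqref{Eq:clarkson} and \eqref{Eq:midpoint}.

Each of these inequalities involves at most five points of $M$. The smallest box $Q$ containing these points is compact, so $M\cap Q$ is median and is a finite union of compact boxes. For $x,y\in M\cap Q$, the map $v\mapsto\med(x,y,v)$ sends $M$ to $M\cap Q$, fixes $x$ and $y$, and is $1$-Lipschitz for the norm. Hence $M\cap Q$ is connected, and its length metric is the restriction of that of $M$. Replacing $M$ by $M\cap Q$, we may assume that $M$ is a finite union of compact boxes.

Let $I_1\subset I_2\subset\cdots$ be finite sets with union $I$, and let $\pi_n\colon\R^I\to\R^{I_n}$ be the projection. Then $M_n:=\pi_n(M)$ is a median box complex in $\R^{I_n}$. We denote its length metric by $d_n$, and we claim that
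\begin{equation}\label{Eq:limit}
\lim_{n\to\infty}d_n(\pi_nx,\pi_ny)=d(x,y)\qquad\text{for all }x,y\in M .
\end{equation}
Projections do not increase lengths, so the sequence on the left is non-decreasing and has a limit $D\leq d(x,y)$. Let $c_n$ be the geodesic in $M_n$ from $\pi_nx$ to $\pi_ny$. It is $D$-Lipschitz for the norm. By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence converges coordinatewise to a path $c\colon[0,1]\to\R^I$ from $x$ to $y$, and $\norm{c(s)-c(t)}\leq D\abs{s-t}$. For each $t$, choose $w_n\in M$ with $\pi_nw_n=c_n(t)$. As $M$ is compact, a further subsequence of $(w_n)$ converges to a point of $M$, which must be $c(t)$. So $c$ is a path in $M$ of length at most $D$, and \eqref{Eq:limit} follows.

Now let $m$ be any midpoint of $x$ and $y$ in $M$, and let $m_n$ be the midpoint of $\pi_nx$ and $\pi_ny$ in $M_n$. By Lemma~\ref{Lem:finite}, we may apply \eqref{Eq:clarkson} in $M_n$ with $z=\pi_nm$. This gives
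\[
d_n(\pi_nm,m_n)^p\leq 2^{-p}\big(d(x,y)^p-d_n(\pi_nx,\pi_ny)^p\big),
\]
and the right-hand side tends to $0$. In view of this and of \eqref{Eq:limit}, the inequalities \eqref{Eq:clarkson} and \eqref{Eq:midpoint} for the spaces $M_n$ yield the same inequalities for $M$ as $n\to\infty$.
\end{proof}


\section{A cocompact median box complex}\label{Sec:action}

We turn to the construction of the complex in Theorem~\ref{Thm:action}. Let $\Gamma$ and $p$ be as in that theorem. We fix a word metric $d_\Gamma$, write $e$ for the identity, and set $\abs{x}:=d_\Gamma(e,x)$. The Gromov product
\[
(x|y)_w:=\tfrac12\big(d_\Gamma(w,x)+d_\Gamma(w,y)-d_\Gamma(x,y)\big)
\]
is $1$-Lipschitz in $x$ and satisfies $(x|y)_w+(x|w)_y=d_\Gamma(w,y)$. We extend it to $x,y\in\Gamma\cup\partial\Gamma$ in the usual way \cite[III.H.3.15--17]{BH}, and we choose an integer $\delta\geq1$ such that
\begin{equation}\label{Eq:hyp}
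(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta
\end{equation}
for all $w\in\Gamma$ and $x,y,z\in\Gamma\cup\partial\Gamma$. Boundary points will only occur in the appendix. We set
\[
k:=5\delta,\qquad L:=8k,\qquad C(c,x):=\{y\in\Gamma:(y|c)_x\leq L\}\quad(c,x\in\Gamma).
\]
One should think of $C(c,x)$ as the cone of points that lie behind $x$ as seen from $c$. It contains the closed ball of radius $L$ about $x$, and it is all of $\Gamma$ if $d_\Gamma(c,x)\leq L$. We write $\osc(u,Y):=\sup_Yu-\inf_Yu$. The exponent $p$ enters the construction only through the following statement, whose proof is postponed to the appendix.

\begin{proposition}\label{Prop:functions}
For every $b\in\Gamma$ with $\abs{b}=L$ there is a function $u_b\colon\Gamma\to[0,1]$ such that $u_b(y)=0$ if $(y|b)_e\leq k$, $u_b(y)=1$ if $(y|b)_e\geq2k$, and
\[
\sum_{x\in\Gamma}\osc\big(u_b,C(e,x)\big)^p<\infty .
\]
\end{proposition}

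Let $I:=\{(a,b)\in\Gamma\times\Gamma:d_\Gamma(a,b)=L\}$ with the diagonal action, and let $\Gamma$ act on $\R^I$ by $(\gamma t)_{\gamma i}=t_i$. We write $t_{ab}$ for $t_{(a,b)}$. Define $f\colon\Gamma\to[0,1]^I$ by $f_{ab}(y):=u_{a^{-1}b}(a^{-1}y)$. Then $f(\gamma y)=\gamma f(y)$, and
\begin{equation}\label{Eq:wall}
f_{ab}(y)=0\ \text{ if }(y|b)_a\leq k,\qquad f_{ab}(y)=1\ \text{ if }(y|b)_a\geq 2k .
\end{equation}
For $i=(c,c')\in I$ and $x\in\Gamma$, let $J_i(x)$ be the smallest closed interval containing $f_i(C(c,x))$. We consider the boxes
\[
K(x):=\prod_{i\in I}J_i(x)\subset[0,1]^I
\]
and the affine $\ell^p$-space $E:=f(e)+\ell^p(I)$.

\begin{lemma}\label{Lem:boxes}
The space $E$ is $\Gamma$-invariant, and the action on $E$ is metrically proper. Each $K(x)$ is a compact box in $E$, we have $K(\gamma x)=\gamma K(x)$, and every bounded subset of $E$ meets $K(x)$ for only finitely many $x$.
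\end{lemma}

\begin{proof}
The equivariance of $K$ follows from that of $f$ and of the cones. If $i=(c,cb)$ with $\abs{b}=L$, then $J_i(e)$ has length $\osc(u_b,C(e,c^{-1}))$. By Proposition~\ref{Prop:functions}, the side lengths of $K(e)$ are $p$-summable, and hence so are those of every $K(x)$. If $d_\Gamma(x,y)\leq 1$, then $f(x),f(y)\in K(x)$, so $f(x)-f(y)\in\ell^p(I)$. Consequently $f(\Gamma)\subset E$, the space $E$ is invariant, and the $K(x)$ are compact boxes in $E$, all of the same diameter.

Let $x=x_0,x_1,\dots,x_n=y$ be a shortest edge path in the Cayley graph. For $0\leq j\leq n-L$ and $i=(x_j,x_{j+L})$, we have $f_i(x)=0$ and $f_i(y)=1$ by \eqref{Eq:wall}. Thus
\begin{equation}\label{Eq:proper}
\#\{i\in I:\abs{f_i(x)-f_i(y)}=1\}\geq d_\Gamma(x,y)-L .
\end{equation}
In particular $\norm{f(x)-f(y)}^p\geq d_\Gamma(x,y)-L$, and the remaining assertions follow.
\end{proof}

The union of the boxes $K(x)$ is cocompact, but it has no reason to be median. We now cut out a median subset of it, by conditions that play the role of the consistency conditions in Sageev's construction.

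\begin{definition}\label{Def:admissible}
A point $t\in[0,1]^I$ is \textit{admissible at} $a\in\Gamma$ if the following holds for every $b\in\Gamma$ with $d_\Gamma(a,b)=L$.
\begin{enumerate}[(i)]
\item If $t_{ab}\neq0$, then $t_i\in J_i(b)$ for all $i=(c,c')\in I$ with $(c|b)_a=0$.
\item If $d_\Gamma(a,a')=L$ and $(a'|b)_a\geq3k$, then $t_{ab}=1$ or $t_{a'a}=1$.
\end{enumerate}
We denote by $N$ the set of all $t\in E\cap[0,1]^I$ that are admissible at every $a\in\Gamma$.
\end{definition}

The set $N$ is $\Gamma$-invariant. For fixed $a$, the definition imposes finitely many conditions, and each of them says that $t$ lies in a union of two boxes. Such a union is median: among three of its points, two lie in the same box, and this box then contains the median. Since $E$ and $[0,1]^I$ are median as well, it follows that \emph{$N$ is median}.

The key step is to show that the conditions are strong enough to locate each point of $N$ at an element of the group.

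\begin{lemma}\label{Lem:cover}
Every $t\in N$ lies in $K(x)$ for some $x\in\Gamma$.
\end{lemma}

\begin{proof}
Consider the set
\[
F:=\{(a,b)\in I: t_{ab}=0\text{ and }(e|b)_a\geq4k\}.
\]
For $i\in F$ we have $f_i(e)-t_i=1$. As $t\in E$, the set $F$ is finite. If it is empty, put $x:=e$. Otherwise, choose $(x,b)\in F$ with $\abs{x}$ maximal. We claim that
\begin{equation}\label{Eq:sink}
t_{ax}\neq0\qquad\text{for all $a\in\Gamma$ with }d_\Gamma(a,x)=L .
\end{equation}
Suppose that $t_{ax}=0$ for such an $a$. If $F$ is empty, then $(e|x)_a=L$, so $(a,x)\in F$, which is absurd. In the other case we have $t_{xb}=t_{ax}=0$, and condition (ii) at $x$ forces $(a|b)_x<3k$. Since $(e|b)_x\geq4k$, it follows from \eqref{Eq:hyp} that $(e|a)_x<3k+\delta\leq 4k$. Hence
\[
(e|x)_a=L-(e|a)_x>4k\qquad\text{and}\qquad\abs{a}=\abs{x}+L-2(e|a)_x>\abs{x}.
\]
So $(a,x)\in F$, contrary to the maximality of $\abs{x}$. This proves \eqref{Eq:sink}.

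Now let $i=(c,c')\in I$. If $d_\Gamma(c,x)\leq L$, then $C(c,x)=\Gamma$. As $f_i(c)=0$ and $f_i(c')=1$, we get $J_i(x)=[0,1]\ni t_i$. Otherwise, let $a$ be the point at distance $L$ from $x$ on a shortest edge path from $c$ to $x$. Then $(c|x)_a=0$, and $t_{ax}\neq0$ by \eqref{Eq:sink}. Condition (i) at $a$ gives $t_i\in J_i(x)$. Thus $t\in K(x)$.
\end{proof}

We also need the conditions to be weak enough that $N$ connects the points of $f(\Gamma)$ and has a locally finite structure. Both facts rest on the following estimates.

\begin{lemma}\label{Lem:estimates}
Let $(a,b)\in I$ and $z\in\Gamma$.
\begin{enumerate}[(i)]
\item If $(c|b)_a=0$ and $(z|b)_a>\delta$, then $(z|c)_a\leq\delta$ and $z\in C(c,b)$.
\item If $d_\Gamma(a,a')=L$ and $(a'|b)_a\geq3k$, then $(z|b)_a\geq2k+\delta$ or $(z|a)_{a'}\geq2k+\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{Eq:hyp}, $\min\{(c|z)_a,(z|b)_a\}\leq\delta$, so $(z|c)_a\leq\delta$. Using $d_\Gamma(c,b)=d_\Gamma(c,a)+L$, we compute
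\[
(z|c)_b=(z|c)_a+L-(z|b)_a<L .
\]
(ii) If $(z|a)_{a'}<2k+\delta$, then $(z|a')_a>L-2k-\delta\geq3k$. So \eqref{Eq:hyp} gives $(z|b)_a\geq3k-\delta\geq2k+\delta$.
\end{proof}

\begin{lemma}\label{Lem:edges}
If $d_\Gamma(x,y)\leq1$, then the smallest box containing $f(x)$ and $f(y)$ is contained in $N$.
\end{lemma}

\begin{proof}
Let $t$ be a point of this box. Then $t\in K(x)\subset E\cap[0,1]^I$. Let $(a,b)\in I$.

If $t_{ab}\neq0$, then $f_{ab}$ is non-zero at $x$ or at $y$. By \eqref{Eq:wall}, both $(x|b)_a$ and $(y|b)_a$ exceed $k-1\geq\delta$. For $i=(c,c')$ with $(c|b)_a=0$, Lemma~\ref{Lem:estimates}(i) yields $x,y\in C(c,b)$. So $J_i(b)$ contains $f_i(x)$ and $f_i(y)$, and hence $t_i$. This verifies condition (i).

Let $a'$ be as in condition (ii). If $t_{ab}\neq1$ and $t_{a'a}\neq1$, then in the same way $(x|b)_a<2k+1$ and $(x|a)_{a'}<2k+1$. This contradicts Lemma~\ref{Lem:estimates}(ii).
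\end{proof}

\begin{lemma}\label{Lem:far}
If $d_\Gamma(a,x)\geq3L$, then every $t\in K(x)$ is admissible at $a$.
\end{lemma}

\begin{proof}
We first note that if $(v,w)\in I$ and $d_\Gamma(v,x)\geq2L$, then
\begin{equation}\label{Eq:detect}
t_{vw}\neq0\ \Rightarrow\ (x|w)_v>k-\delta,\qquad
t_{vw}\neq1\ \Rightarrow\ (x|w)_v<2k+\delta .
\end{equation}
Indeed, every $y\in C(v,x)$ satisfies $(x|y)_v=d_\Gamma(v,x)-(y|v)_x\geq L$. If $t_{vw}\neq0$, then $f_{vw}$ does not vanish identically on $C(v,x)$, so there is such a $y$ with $(y|w)_v>k$. If $t_{vw}\neq1$, there is one with $(y|w)_v<2k$. In both cases the conclusion follows from \eqref{Eq:hyp}.

Now let $d_\Gamma(a,b)=L$. If $a'$ is as in condition (ii), then $d_\Gamma(a',x)\geq2L$. So condition (ii) follows from \eqref{Eq:detect}, applied to $(a,b)$ and to $(a',a)$, and from Lemma~\ref{Lem:estimates}(ii).

For condition (i), suppose that $t_{ab}\neq0$ and $(c|b)_a=0$. It suffices to show that $C(c,x)\subset C(c,b)$, for then $t_i\in J_i(x)\subset J_i(b)$ for all $i=(c,c')$. By \eqref{Eq:detect} we have $(x|b)_a>k-\delta>\delta$, so $(x|c)_a\leq\delta$ by Lemma~\ref{Lem:estimates}(i). Therefore
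\[
(a|c)_x=d_\Gamma(a,x)-(x|c)_a\geq3L-\delta>L+\delta .
\]
Let $z\in C(c,x)$. By \eqref{Eq:hyp}, $\min\{(z|a)_x,(a|c)_x\}\leq(z|c)_x+\delta\leq L+\delta$, so $(z|a)_x\leq L+\delta$. Hence $(z|x)_a\geq2L-\delta>k$, and
\[
(z|b)_a\geq\min\{(z|x)_a,(x|b)_a\}-\delta>k-2\delta>\delta .
\]
Lemma~\ref{Lem:estimates}(i) now gives $z\in C(c,b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:action}]
By Lemma~\ref{Lem:far}, the set $N\cap K(x)$ is cut out of the compact box $K(x)$ by finitely many conditions, each of which defines a union of two boxes. So it is a finite union of compact boxes. By Lemmas~\ref{Lem:cover} and \ref{Lem:boxes}, $N$ is the union of a family of compact boxes, only finitely many of which meet any bounded set.

By Lemma~\ref{Lem:edges}, the set $f(\Gamma)$ lies in a single connected component $M$ of $N$. This component is $\Gamma$-invariant, because $N$ and $f(\Gamma)$ are. It is the union of those boxes of the family that it meets, and in particular it is closed in $E$. Since $N$ is median, $\med(M\times M\times M)$ is a connected subset of $N$. It contains $M$, so it equals $M$. Thus $M$ is a median box complex.

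The group acts on $M$ by isometries of the length metric. This metric dominates the norm distance, so the action is proper by Lemma~\ref{Lem:boxes}. By Lemma~\ref{Lem:cover}, the translates of the compact set $M\cap K(e)$ cover $M$. Hence the action is geometric.
\end{proof}

The following example shows that $M$ can be infinite dimensional, however the functions $u_b$ are chosen.

\begin{example}\label{Ex:kazhdan}
Suppose that $\Gamma$ has property (T), for instance that it is a cocompact lattice in $\mathrm{Sp}(n,1)$ with $n\geq2$. If $f(s)-f(e)$ had finite support for every generator $s$, then $\Gamma$ would act isometrically on the affine Hilbert space $f(e)+\ell^2(I)$. The orbits would be unbounded by \eqref{Eq:proper}, which property (T) rules out. So for some generator $s$, the points $f(e)$ and $f(s)$ differ in infinitely many coordinates. By Lemma~\ref{Lem:edges}, $M$ then contains a box homeomorphic to the Hilbert cube.
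\end{example}


\section{Proof of Theorem~\ref{Thm:main}}

It remains to assemble the results of the previous sections.

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
An elementary hyperbolic group is finite or virtually infinite cyclic. It acts geometrically on a point or on $\R$, and these are Busemann spaces satisfying \eqref{Eq:clarkson}. Let $\Gamma$ be non-elementary. Then $\Confdim(\partial\Gamma)$ is finite. For any $p\geq2$ with $p>\Confdim(\partial\Gamma)$, Theorem~\ref{Thm:action} provides a geometric action on a median box complex in an affine $\ell^p$-space. By Theorem~\ref{Thm:complex}, this complex is a proper Busemann space that satisfies \eqref{Eq:clarkson}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{Cor:cat0} and \ref{Cor:separation}]
If $\Confdim(\partial\Gamma)<2$, we may take $p=2$ in Theorem~\ref{Thm:main}. Then \eqref{Eq:clarkson} is the CN inequality of Bruhat and Tits, and a geodesic space that satisfies it is CAT(0) \cite[II.1.9]{BH}. This proves Corollary~\ref{Cor:cat0}. By the main result of \cite{openai}, there is a hyperbolic group with no geometric action on a proper CAT(0) space. Theorem~\ref{Thm:main} applied to this group gives Corollary~\ref{Cor:separation}.
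\end{proof}


\appendix
\section{Proof of Proposition~\ref{Prop:functions}}

The functions $u_b$ are obtained by extending Lipschitz functions from the boundary, following Bourdon and Pajot \cite{BP}. We give the details, because we need to control oscillations on entire cones and not only along edges. All Gromov products in this appendix are based at $e$.

Fix a visual metric $v$ on $\partial\Gamma$, so that $v(\xi,\eta)$ is comparable to $\exp(-\varepsilon(\xi|\eta))$ for some $\varepsilon>0$. A metric $\rho$ on $\partial\Gamma$ is \textit{quasisymmetric} to $v$ if there is a homeomorphism $\theta$ of $[0,\infty)$ such that
\[
v(\xi,\eta)\leq t\,v(\xi,\zeta)\quad\Rightarrow\quad\rho(\xi,\eta)\leq\theta(t)\,\rho(\xi,\zeta)
\]
for all $\xi,\eta,\zeta\in\partial\Gamma$ and $t\geq0$. It is \textit{Ahlfors $Q$-regular} if there is a finite Borel measure $\nu$ such that the measure of every open ball of radius $r\leq\operatorname{diam}(\partial\Gamma,\rho)$ is comparable to $r^Q$, with uniform constants. By definition, $\Confdim(\partial\Gamma)$ is the infimum of all $Q$ for which there is a $Q$-regular metric quasisymmetric to $v$.

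We use two known facts. As $\Gamma$ is non-elementary, $v$ itself is Ahlfors regular of positive dimension \cite{coornaert}. Hence $\Confdim(\partial\Gamma)<\infty$, and $(\partial\Gamma,v)$ is uniformly perfect. Moreover, a quasisymmetric map defined on a bounded uniformly perfect space is H\"older continuous \cite[Corollary~11.5]{heinonen}.

\begin{proof}[Proof of Proposition~\ref{Prop:functions}]
Choose $Q<p$ and a $Q$-regular metric $\rho$ that is quasisymmetric to $v$, with measure $\nu$. Below, $C_1,C_2,\dots$ denote constants that do not depend on $x$ or $n$.

For every $y\in\Gamma$ there is a point $\xi(y)\in\partial\Gamma$ with
\begin{equation}\label{Eq:visual}
(y|\xi(y))\geq\abs{y}-\delta .
\end{equation}
Indeed, the Cayley graph contains a bi-infinite geodesic edge path, and by homogeneity it contains one, say $(y_n)_{n\in\mathbb Z}$, with $y_0=y$. By \eqref{Eq:hyp} with base point $y$, for each $n$ one of the numbers $(y|y_n)$ and $(y|y_{-n})$ is at least $\abs{y}-\delta$. So one of the two endpoints satisfies \eqref{Eq:visual}.

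\medskip
\noindent\textbf{Step 1.} We define the function. Let
\[
Z_0:=\{\eta\in\partial\Gamma:(\eta|b)\leq k+\delta\},\qquad Z_1:=\{\zeta\in\partial\Gamma:(\zeta|b)\geq2k-2\delta\}.
\]
Since $2k-2\delta>k+2\delta$, inequality \eqref{Eq:hyp} gives $(\eta|\zeta)\leq k+2\delta$ for $\eta\in Z_0$ and $\zeta\in Z_1$. So $Z_0$ and $Z_1$ have disjoint closures in the compact space $\partial\Gamma$. Hence there is a $\rho$-Lipschitz function $\varphi\colon\partial\Gamma\to[0,1]$ that equals $0$ on $Z_0$ and $1$ on $Z_1$. We set
\[
u_b(y):=\begin{cases}\varphi(\xi(y))&\text{if }\abs{y}>k+2\delta,\\ 0&\text{otherwise.}\end{cases}
\]
If $(y|b)\geq2k$, then $\abs{y}\geq2k>k+2\delta$, and $(\xi(y)|b)\geq2k-2\delta$ by \eqref{Eq:hyp} and \eqref{Eq:visual}. So $u_b(y)=1$. If $(y|b)\leq k$ and $\abs{y}>k+2\delta$, then $(y|\xi(y))>k+\delta$, and \eqref{Eq:hyp} gives $(\xi(y)|b)\leq k+\delta$. So $u_b(y)=0$ whenever $(y|b)\leq k$.

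\medskip
\noindent\textbf{Step 2.} We bound the oscillation. For $x\in\Gamma$, let
\[
S(x):=\{\eta\in\partial\Gamma:(\xi(x)|\eta)\geq\abs{x}-L-3\delta\},\qquad r(x):=\sup_{\eta\in S(x)}\rho(\xi(x),\eta).
\]
If $y\in C(e,x)$, then $\abs{y}\geq(x|y)\geq\abs{x}-L$. Applying \eqref{Eq:hyp} twice along the chain $\xi(x),x,y,\xi(y)$, we find that $\xi(y)\in S(x)$. Hence
\[
\osc(u_b,C(e,x))\leq2\operatorname{Lip}(\varphi)\,r(x)\qquad\text{if }\abs{x}>L+k+2\delta .
\]
Only finitely many $x$ are excluded, so it suffices to show that $\sum_xr(x)^p<\infty$.

\medskip
\noindent\textbf{Step 3.} We estimate this sum. For $\eta\in S(x)$ we have $v(\xi(x),\eta)\leq C_1\exp(-\varepsilon\abs{x})$. By H\"older continuity, there is $\alpha>0$ such that
\begin{equation}\label{Eq:decay}
r(x)\leq C_2\exp(-\alpha\abs{x}).
\end{equation}
If $\eta\in S(x)$ and $\zeta\notin S(x)$, then $(\xi(x)|\eta)>(\xi(x)|\zeta)$, so $v(\xi(x),\eta)\leq C_3\,v(\xi(x),\zeta)$. By quasisymmetry, $\rho(\xi(x),\eta)\leq H\rho(\xi(x),\zeta)$ with $H:=\max\{1,\theta(C_3)\}$. Therefore the open $\rho$-ball $U(x)$ of radius $r(x)/H$ about $\xi(x)$ is contained in $S(x)$.

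Suppose that $\abs{x}=\abs{x'}=n$ and $\eta\in S(x)\cap S(x')$. Applying \eqref{Eq:hyp} three times along the chain $x,\xi(x),\eta,\xi(x'),x'$, we get $(x|x')\geq n-L-6\delta$, that is, $d_\Gamma(x,x')\leq2L+12\delta$. So the balls $U(x)$ with $\abs{x}=n$ have multiplicity bounded independently of $n$. By $Q$-regularity,
\[
\sum_{\abs{x}=n}r(x)^Q\leq C_4\sum_{\abs{x}=n}\nu(U(x))\leq C_5 .
\]
Together with \eqref{Eq:decay}, this yields
\[
\sum_{x\in\Gamma}r(x)^p\leq C_5\,C_2^{\,p-Q}\sum_{n\geq0}\exp\big(-\alpha(p-Q)n\big)<\infty . \qedhere
\]
\end{proof}


\begin{thebibliography}{99}

\bibitem{AB}
S.~B. Alexander and R.~L. Bishop.
The Hadamard--Cartan theorem in locally convex metric spaces.
\textit{Enseign. Math. (2)}, 36:309--320, 1990.

\bibitem{BM}
G.~Basso and B.~Miesch.
Conical geodesic bicombings on subsets of normed vector spaces.
\textit{Adv. Geom.}, 19, 2019. arXiv:1604.04163.

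\bibitem{bourdon}
M.~Bourdon.
Cohomologie et actions isom\'etriques propres sur les espaces $L_p$.
In \textit{Geometry, topology, and dynamics in negative curvature}, London Math. Soc. Lecture Note Ser. 425. Cambridge Univ. Press, 2016.

\bibitem{BP}
M.~Bourdon and H.~Pajot.
Cohomologie $\ell_p$ et espaces de Besov.
\textit{J. Reine Angew. Math.}, 558:85--108, 2003.

\bibitem{bowditch}
B.~H. Bowditch.
A topological characterisation of hyperbolic groups.
\textit{J. Amer. Math. Soc.}, 11:643--667, 1998.

\bibitem{GAGTA}
H.~Bradford, C.~H. Cashen, F.~Fournier-Facio, N.~Matte Bon, and H.~Petyt.
GAGTA 2023 problem session. arXiv:2310.04207.

\bibitem{BH}
M.~R. Bridson and A.~Haefliger.
\textit{Metric spaces of non-positive curvature}.
Grundlehren Math. Wiss. 319. Springer, 1999.

\bibitem{coornaert}
M.~Coornaert.
Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov.
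\textit{Pacific J. Math.}, 159:241--270, 1993.

\bibitem{DL}
D.~Descombes and U.~Lang.
Convex geodesic bicombings and hyperbolicity.
\textit{Geom. Dedicata}, 177:367--384, 2015.

\bibitem{gromov}
M.~Gromov.
Asymptotic invariants of infinite groups.
In \textit{Geometric group theory, Vol.~2}, London Math. Soc. Lecture Note Ser. 182. Cambridge Univ. Press, 1993.

\bibitem{HHP}
T.~Haettel, N.~Hoda, and H.~Petyt.
$\ell^p$ metrics on cell complexes. arXiv:2302.03801.

\bibitem{heinonen}
J.~Heinonen.
\textit{Lectures on analysis on metric spaces}.
Universitext. Springer, 2001.

\bibitem{lang}
U.~Lang.
Injective hulls of certain discrete metric spaces and groups.
\textit{J. Topol. Anal.}, 5:297--331, 2013.

\bibitem{openai}
OpenAI.
A hyperbolic group with no geometric CAT(0) action.
Preprint, September 2026. \texttt{github.com/openai/math}.

\bibitem{OP}
M.~Owen and J.~S. Provan.
A fast algorithm for computing geodesic distances in tree space.
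\textit{IEEE/ACM Trans. Comput. Biol. Bioinform.}, 8:2--13, 2011.

\bibitem{sageev}
M.~Sageev.
Ends of group pairs and non-positively curved cube complexes.
\textit{Proc. London Math. Soc. (3)}, 71:585--617, 1995.

\bibitem{taylor}
W.~Taylor.
Varieties obeying homotopy laws.
\textit{Canad. J. Math.}, 29:498--527, 1977.

\bibitem{yu}
G.~Yu.
Hyperbolic groups admit proper affine isometric actions on $\ell^p$-spaces.
\textit{Geom. Funct. Anal.}, 15:1144--1151, 2005.

\end{thebibliography}

\end{document}
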